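\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\bz}{\mathbf z}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Err}{Err}

\title[Uniform independence of $2$-class groups]{Uniform asymptotic independence of $2$-class groups in correlated tuples of quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
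\begin{document}

\begin{abstract}
Let $d_1,\dots,d_m$ be squarefree integers whose absolute values are distinct and at most $Q$, and let $d\le X$ be a random positive squarefree integer prime to $2d_1\cdots d_m$. We prove that the groups $2\Cl_{\Q(\sqrt{d_id})}[2^\infty]$ are within
\[
C_m^{\omega(2d_1\cdots d_m)}(\log Q/\log X)^{1/4}
\]
in total variation of independent Cohen--Lenstra groups. The exponent $1/4$ is optimal, and an exponential dependence on the number of prime factors is necessary. Multipliers with boundedly many prime factors may thus be as large as $X^{o(1)}$. Under GRH they may be as large as $\exp(X^{o(1)})$, and that range is best possible.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}

Gerth \cite{Gerth} predicted that $2\Cl_K[2^\infty]$, for quadratic fields $K$ of unit rank $e\in\{0,1\}$, follows the Cohen--Lenstra measure
\[
\mu_e(G)=\frac{\prod_{j>e}(1-2^{-j})}{|G|^e\,|\operatorname{Aut}G|}.
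\]
Write $\pi_e$ for the law of the rank of $G$ under $\mu_e$. Fouvry and Kl\"uners \cite{FK} proved that the $4$-rank of $\Cl_K$ has limiting law $\pi_e$. Smith \cite{Smith17,Smith} proved the whole prediction, with error $\exp(-c\sqrt{\log\log\log X})$ \cite[II, Theorem 2.14]{Smith}.

Xu and Zhu \cite{XZ} compared $\Q(\sqrt{-d})$ with $\Q(\sqrt{-d_0d})$ for a fixed $d_0>1$. Their main theorem says that the two $4$-ranks have joint law $\pi_0\otimes\pi_0$ up to $O_{d_0}((\log\log X)^{-c(d_0)})$, and they conjecture independence of the whole groups.

The dependence on $d_0$ is a real feature of the problem. If $d_0\equiv1\bmod8$ is prime and all prime factors of $d$ are squares modulo $d_0$, the two $4$-ranks differ by exactly one. We therefore ask how large $X$ must be, in terms of the multipliers, before independence sets in, and how fast it then does so.

\subsection{Main results}

Let $d_1,\dots,d_m$ be squarefree integers of either sign with distinct absolute values. This hypothesis is needed, because reflection ties $\Q(\sqrt D)$ to $\Q(\sqrt{-D})$. Put $e_i=1$ if $d_i>0$ and $e_i=0$ otherwise. Let $\Sigma$ be the set of primes dividing $2d_1\cdots d_m$, and let $\omega_0=|\Sigma|$. For $d$ uniform in
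\[
\mathcal F(X)=\{0<d\le X:\ d\text{ squarefree and prime to }\Sigma\},
\]
put
\[
\Err(X)=\dtv\Bigl(\Law\bigl(2\Cl_{\Q(\sqrt{d_id})}[2^\infty]\bigr)_{i\le m},\ \mu_{e_1}\otimes\dots\otimes\mu_{e_m}\Bigr).
\]
The supply of quadratic nonresidues is measured by
\[
\DD(a)=\sum_{2<p\le X,\ (a/p)\ne1}\frac1p,\qquad
\delta=\max_{a,c}\frac{\exp(-\DD(ac))}{c}.
\]
Here $a$ runs over the squarefree divisors of $2d_1\cdots d_m$ of either sign, $c$ runs over the positive squarefree integers prime to $\Sigma$, and $ac\ne1$. Our principal theorem places no bound on the size of the $d_i$.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $m$, such that
\[
\Err(X)\le C^{\omega_0}\,\delta^{1/2}
\]
for all $d_1,\dots,d_m$ as above and all $X\ge3$.
\end{theorem}

\begin{corollary}\label{cor:size}
If $Q\ge16$ and all $|d_i|\le Q$, then, with $C=C(m)$,
\[
\Err(X)\le C^{\omega_0}\Bigl(\frac{\log Q}{\log X}\Bigr)^{1/4}.
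\]
Under GRH for quadratic Dirichlet $L$-functions, $\log Q$ can be replaced by $\log\log Q$.
\end{corollary}

For the fixed pair $(-1,-d_0)$, this gives \cite[Conjecture 1.2]{XZ} with error $O((\log X)^{-1/4})$. The next theorem shows that the exponent, the range and the factor $C^{\omega_0}$ all reflect actual obstructions.

\begin{theorem}\label{thm:sharp}
Let $m=2$.
\begin{enumerate}
\item[(i)] For fixed $d_1,d_2$, the joint law of the two $4$-ranks has distance at least $(\log X)^{-1/4-o(1)}$ from every product measure.
\item[(ii)] Let $(d_1,d_2)=(-1,-q)$, where $q\equiv1\bmod8$ is prime and $\DD(q)\le A$. Then $\Err(X)\gg_A1$ for $X$ large in terms of $A$. In particular, for every $\epsilon>0$ and all large $X$, some prime $q\le\exp(X^\epsilon)$ has $\Err(X)\gg_\epsilon1$.
\item[(iii)] There are $d_0=d_0(X)$ with $\omega(d_0)\le3\log\log X$ and $\log d_0\ll(\log\log X)^6$ such that $\Err(X)\to1$ for the pair $(-1,-d_0)$.
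\end{enumerate}
\end{theorem}

We do not obtain a range beyond $Q=X^{o(1)}$ without GRH. By (ii), doing so would require $\DD(q)\to\infty$ when $X$ is a fixed power of $q$, which to our knowledge is open. We also do not determine the best $C$.

\subsection{Proof strategy and random-matrix results}

We lift the R\'edei matrix to a matrix over $\Z_2$ that determines $2\Cl[2^\infty]$. Its entries are Fox derivatives of words representing Frobenius elements. This construction is a variant of Koch's presentation \cite{Koch} and of Morishita's arithmetic Alexander matrices \cite{Mor}. Following Smith, we let the prime factors of $d$ vary in boxes. All symbols involving the multipliers are constant on a box, and our character-sum estimates hold for arbitrary dense sets of primes. For this reason the size of the $d_i$ plays no role.

Modulo $2$, the problem becomes one about a random Lagrangian, in the spirit of Poonen--Rains \cite{PR}.

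\begin{theorem}\label{thm:rmt}
Let $\mathsf S$ be a symplectic $\F$-space of dimension $2n$, let $\mathsf O$ be a Lagrangian, and let $\Gamma$ be uniform among the Lagrangians complementary to $\mathsf O$. Let $\Lambda_1,\dots,\Lambda_m$ be subspaces with $\dim\Lambda_i=n-e_i$. Suppose that any two of the $2m+1$ spaces $\mathsf O,\Lambda_i,\Lambda_i^\perp$ meet in dimension at most $n-H$. Then
\[
\bigl\|\Law(\dim\Gamma\cap\Lambda_i)_{i\le m}-\pi_{e_1}\otimes\dots\otimes\pi_{e_m}\bigr\|_1\ll_m2^{-H}.
\]
\end{theorem}

The proof uses the truncated moment inversion of Xu--Zhu, one coordinate at a time.

For the higher levels we use Smith's idea of differencing over cubes of twists, and our higher symbols are versions of his governing expansions. Over function fields, Koymans--Pagano--Shusterman \cite{KPS} and Shen \cite{Shen} obtain power savings for nonvanishing from this idea. Shen also works on a free pro-$2$ group and iterates Cauchy--Schwarz. We add three devices.
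\begin{itemize}
\item The Frobenius words are chosen at random, so expansions that do not exist contribute zero.
\item Linnik's device of raising a short sum to a high power \cite{Linnik} removes the need for large gaps between prime factors.
\item Resampling a few primes makes the contributions of different kernel vectors almost orthogonal.
\end{itemize}

\subsection{Organization of the paper}

Section \ref{sec:matrix} constructs the $2$-adic matrix. Section \ref{sec:box} treats boxes and character sums. Section \ref{sec:joint} proves Theorem \ref{thm:rmt} and controls the higher pairings on a box. Section \ref{sec:proof} deduces the main results.

\section{A $2$-adic R\'edei matrix}\label{sec:matrix}

We write $[a/p]\in\F$ for the additive Kronecker symbol. For odd $a$, we write $a^*$ for the one of $\pm a$ that is $1\bmod4$.

\subsection{Generators and relations}

Fix a finite set $S$ of primes containing $2$, and put $K_S=\Q(\sqrt{-1},\sqrt p:p\in S)$. Let $G$ be the Galois group over $\Q$ of the maximal pro-$2$ extension of $K_S$ unramified at all finite places. For $p\in S$, let $\mathcal D_p$ be the Galois group over $\Q_p$ of the maximal unramified pro-$2$ extension of the completion of $K_S$. Then $\mathcal D_p=I_p\times\sigma_p^{\Z_2}$, where $\sigma_p$ is a Frobenius element. The inertia group $I_p$ is $(\Z/2)^2$ for $p=2$, and is generated by an involution $\tau_p$ for odd $p$.

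An embedding $\overline\Q\to\overline\Q_p$ gives a map $\iota_p:\mathcal D_p\to G$. Let $F$ be the free pro-$2$ product of the $I_p$. The maps $\iota_p$ define $\pi:F\to G$, which is onto because every quadratic field ramifies at a finite prime. A \emph{marking} is a choice of the $\iota_p$ together with elements $\phi_p\in\pi^{-1}(\iota_p\sigma_p)$.

\begin{lemma}\label{lem:koch}
A homomorphism $\rho$ from $F$ to a finite $2$-group $P$ factors through $\pi$ if and only if $\rho(\phi_p)$ centralizes $\rho(I_p)$ for all $p\in S$.
\end{lemma}

\begin{proof}
Necessity is clear. For sufficiency we induct on $|P|$. Take a central subgroup $Z$ of order $2$, and write $\rho\bmod Z=\rho'\pi$. At $p\in S$, the map $\rho'\iota_p$ has the lift $\rho_p$ given by $\rho|_{I_p}$ and $\sigma_p\mapsto\rho(\phi_p)$. At $p\notin S$ there is an unramified local lift $\rho_p$. The obstruction to lifting $\rho'$ on $G_\Q$ lies in $\operatorname{Br}(\Q)[2]$ and vanishes at all finite places, so it vanishes by reciprocity.

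A global lift differs from each $\rho_p$ by a local quadratic character, and almost all of these are unramified. Some global quadratic character has the same restrictions to inertia. Twisting by it gives a lift $\tilde\rho$ that agrees with every $\rho_p$ on inertia. Then $\tilde\rho$ is unramified over $K_S$ at finite places, so it factors through $G$. Finally, $\tilde\rho\pi=\rho$ on each $I_p$.
\end{proof}

\subsection{The matrix and the class group}

Let $D\ne1$ be squarefree and supported on $S$. Let $\chi:F\to\{\pm1\}$ be the character of $K=\Q(\sqrt D)$, let $P$ be the set of ramified primes, and let $\Delta_q$, $q\in P$, be the prime discriminants. Define $\partial_q:F\to\Z_2$ by the rule
\[
\partial_q(gh)=\partial_q(g)+\chi(g)\partial_q(h),
\]
with $\partial_q=(1-\chi)/2$ on $I_q$ and $\partial_q=0$ on the other inertia groups. Then $\sum_q\partial_q=(1-\chi)/2$. Define the $P\times P$ matrix $A=A(D)$ by
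\[
A_{pq}=\partial_q(\phi_p)\quad(p\ne q),\qquad A\mathbf1=0.
\]

Its reduction $\bar A$ has off-diagonal entries $[\Delta_q/p]$, so it is the R\'edei matrix. For $v,w\in\F^P$, put $\Delta_v=\prod\Delta_p^{v_p}$ and $p_w=\prod p^{w_p}$. At odd $q\in P$, quadratic reciprocity gives $\bar A_{qq}=[(-D/q)/q]$ and
\begin{equation}\label{eq:redei}
(\bar Av)_q=[\Delta_v/q]\ \text{ if }v_q=0,\qquad
(\bar A^\top w)_q=\begin{cases}[p_w/q],&w_q=0,\\ [(-p_wD/q^2)/q],&w_q=1.\end{cases}
\end{equation}

Fix an odd prime $p_0\mid D$. Form $A^\circ$ by deleting column $p_0$ of $A$, and also row $p_0$ if $D<0$.

\begin{proposition}\label{prop:class}
Suppose that $D$ has a prime factor $q\equiv3\bmod4$. Then $2\Cl_K[2^\infty]$ is isomorphic to the kernel of $A^\circ$ on vectors over $\Q_2/\Z_2$. If $D<0$, the rows $p\mid D$ of $\bar A$ sum to zero.
\end{proposition}

\begin{proof}
For $v\in(\Q_2/\Z_2)^P$ put $\psi_v=\sum v_q\partial_q$. The maps $(\psi_v,\chi)$ are exactly the homomorphisms $F\to(\Q_2/\Z_2)\rtimes\{\pm1\}$ over $\chi$ that kill every $I_p\cap\ker\chi$. For $p\in P$ choose $\phi_p'\in\phi_pI_p\cap\ker\chi$. Then $\psi_v(\phi_p')=(Av)_p$. A translation commutes with a reflection exactly when it is $2$-torsion. By Lemma \ref{lem:koch}, $\psi_v$ therefore descends to $G$ exactly when $2Av=0$.

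In that case $\psi_v$ restricts to a character of the narrow class group $\Cl_K^+$, with value $(Av)_p$ at the prime above $p$. This character is trivial exactly when $v$ is constant. Every character of $2$-power order arises, since the narrow Hilbert class field is generalized dihedral over $\Q$. So $\{v:v_{p_0}=0,\ 2Av=0\}$ is dual to $\Cl_K^+[2^\infty]$. By divisibility, twice this group is $\{v:v_{p_0}=0,\ Av=0\}$.

If $D<0$, the principal ideal $(\sqrt D)$ gives $\sum_{p\mid D}(Av)_p=0$ whenever $2Av=0$. This proves the last assertion. It also shows that row $p_0$ is redundant: if $Av$ were nonzero and supported at $p_0$, some $2^jv$ would violate the relation.

If $D>0$, the kernel of $\Cl_K^+\to\Cl_K$ is generated by complex conjugation. The genus character of $-q$ is nontrivial on it. So the kernel is a direct summand of order $2$, and $2\Cl_K^+\cong2\Cl_K$.
\end{proof}

\subsection{Dependence on the prime factors}

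Let $U\subseteq S$ consist of odd primes, and let $q\in S\setminus U$ be odd. Let $F$ act on $\F[T_p:p\in U]/(T_p^2)$, with $\tau_p$ acting as $1+T_p$ for $p\in U$ and the other inertia groups acting trivially. Take the crossed homomorphism that sends $\tau_q$ to $1$ and the other inertia groups to $0$. Let $c_{U,q}:F\to\F$ be its coefficient of $\prod_{p\in U}T_p$.

Let $X_j\subset S$, $j\in J$, be disjoint sets of odd primes not dividing a squarefree integer $D_0$, each lying in one class modulo $4$. Consider $A(D_0\prod x_j)$ for $x_j\in X_j$, and label the row and column of $x_j$ by $j$. Call a function of $(x_j)$ \emph{degenerate} if it is a sum of functions each of which omits a variable.

\begin{lemma}\label{lem:degree}
Let $|J|=k+1\ge3$ and $p\ne q$. Modulo $2^k$, the entry $A_{pq}$ is degenerate unless $p,q\in J$. In that case it differs by a degenerate function from
\[
2^{k-1}c_{\{x_j:j\ne p,q\},\,x_q}(\phi_{x_p}).
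\]
In particular, every entry of $A\bmod2^{k-1}$ is degenerate.
\end{lemma}

\begin{proof}
Let $q'$ be the prime at index $q$, and put $\mathcal X=\bigcup X_j\setminus\{q'\}$. Let $F$ act on $\Z_2[T_l:l\in\mathcal X]/(T_l^2+2T_l)$, with $\tau_l$ acting as $1+T_l$ for $l\in\mathcal X$ and the other inertia groups acting through $\chi$. This action depends on the variables only through $q'$. The generator values of $\partial_{q'}$ define a crossed homomorphism into this ring, say $\sum_UC_{U,q'}\prod_{l\in U}T_l$.

Set $T_l=-2$ at the chosen primes and $T_l=0$ at the others. This gives
\[
\partial_{q'}=\sum_{U\subseteq\{x_j\}\setminus\{q'\}}(-2)^{|U|}C_{U,q'}.
\]
Only $|U|\le k-1$ matters modulo $2^k$. The corresponding term of $A_{pq}$ depends on $U$ and on the primes at $p$ and $q$. It can involve all $k+1$ variables only in the stated case, and there $C_{U,q'}\equiv c_{U,q'}\bmod2$.
\end{proof}

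\section{From arithmetic boxes to random Lagrangians}\label{sec:box}

Put $L=\log\log X$. Implied constants depend only on $m$ unless stated otherwise, and $a\lesssim b$ means $a\le C^{\omega_0}b$ with $C=C(m)$. The choice $ac=-1$ shows that $\delta\gg(\log X)^{-1/2}$. In proving Theorem \ref{thm:main} we may therefore assume that $X$ is large and $\omega_0\le L$.

Removing the primes of $\Sigma$ from a squarefree integer shows that $|\mathcal F(X)|\gg2^{-\omega_0}X$. We use the standard bound \cite{HR}
\begin{equation}\label{eq:mean}
\sum_{d\le x}\mu^2(d)g(d)\ll_Ax\exp\Bigl(\sum_{p\le x}\frac{g(p)-1}p\Bigr)
\end{equation}
for multiplicative $g$ with $0\le g(p)\le A$. For nonsquare $a$ we also have
\begin{equation}\label{eq:char}
\sum_{2<p\le X}\frac{(a/p)}p=\log L\Bigl(1+\frac1{\log X},\Bigl(\frac{4a}{\cdot}\Bigr)\Bigr)+O(1)\le\log\log(4|a|)+O(1).
\end{equation}

\subsection{Admissible boxes}

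Put $y=\exp(2L^5)$. The prime factors of $d$ up to $y$ are \emph{frozen}. Let $d'$ be their product, and put $f=\omega(d')$ and $b=f+\omega_0$. Given $d'$, the \emph{type} of a prime $p>y$ outside $\Sigma$ records $(-1/p)$ and all $(q/p)$ with $q\in\Sigma$ or $q\mid d'$. Cut $(y,\infty)$ into intervals $(t,t(1+1/\log X)]$. A \emph{cell} is the set of primes of one type in one interval.

A \emph{box} is the set of products $d'x_0\cdots x_n$ with $x_j\in X_j$, where $X_0,\dots,X_n$ are distinct cells. Let $t_j$ be the left endpoint of the interval of $X_j$. Different boxes are disjoint. A box is \emph{admissible} if:
\begin{enumerate}
\item[(a)] it lies in $\mathcal F(X)$, with $n\ge1$ and $\omega(d)\le3L$;
\item[(b)] $|X_j|\ge t_j/(\log X)^{10}$ for all $j$;
\item[(c)] no pair $(a,c)$ as in the definition of $\delta$ has $c\mid d'$ and $(ac/p)=1$ for all $p\mid d/c$.
\end{enumerate}
Condition (c) does not depend on the choice of $d$ in the box.

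\begin{lemma}\label{lem:cover}
The proportion of $\mathcal F(X)$ outside admissible boxes is $\lesssim\delta+(\log X)^{-0.29}$.
\end{lemma}

\begin{proof}
By \eqref{eq:mean}, the $d$ with $\omega(d)>3L$ or with fewer than two prime factors above $y$ have proportion $\lesssim(\log X)^{-1/3}$. For the others, $d'\le\exp(6L^6)$. The integers with two prime factors in one interval number $O(XL/\log X)$. The same bound holds for those whose box extends beyond $X$, as they exceed $X(1+1/\log X)^{-3L}$.

For each $d'$ there are $O((\log X)^3)$ types and $O((\log X)^2)$ relevant intervals. So the primes in cells violating (b) have reciprocal sum $O((\log X)^{-5})$. This suffices, since $\sum1/d'\ll L^5$.

By \eqref{eq:mean}, condition (c) fails for a proportion $\lesssim\sum_{a,c}c^{-1}\exp(-\DD(ac))$, where $c\le\exp(6L^6)$. Fix $a$, and take eight distinct values $c_i$. Cauchy--Schwarz, together with \eqref{eq:char} for the products $c_ic_j$, gives
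\[
\sum_{2<p\le X}\frac1p\sum_i\Bigl(\frac{ac_i}p\Bigr)\le\sum_{2<p\le X}\frac1p\Bigl|\sum_i\Bigl(\frac{c_i}p\Bigr)\Bigr|\le(\sqrt8+o(1))L.
\]
Hence $\DD(ac_i)\ge0.3L$ for some $i$. So at most seven values of $c$ have $\DD(ac)<0.3L$, and the sum over $c$ is at most $7\delta+O(L^6(\log X)^{-0.3})$.
\end{proof}

\subsection{Equidistribution of residue symbols}

Fix an admissible box, with its uniform measure. We call $0,\dots,n$ the \emph{core} indices. Put $\xi_{jl}=[x_j/x_l]$ for $j<l$.

\begin{lemma}\label{lem:legendre}
Let $Y$ be a set of core indices, and let $x$ denote the coordinates outside $Y$. For all but a proportion $e^{-L^4}$ of the $x$, the following holds. Given $x$, each assignment of the $\xi_{jl}$ with $\{j,l\}\cap Y\ne\emptyset$ has probability within a factor $1\pm e^{-L^4}$ of the uniform one.
\end{lemma}

\begin{proof}
Heath-Brown \cite[Lemma 4]{HB} shows that $\sum\alpha_u\beta_v(u/v)\ll UV\min(U,V)^{-1/32}$. Here the coefficients are bounded by $1$, and $u\in(U,2U]$ and $v\in(V,2V]$ are odd and squarefree.

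Let $\psi$ be a nontrivial character of the symbols in question. It involves the symbol of some pair $\{j,l\}$ with $j\in Y$. Write $\E|\E(\psi\mid x)|=\E[g(x)\psi]$ with $|g|\le1$, and fix all coordinates except $x_j$ and $x_l$. What remains is a bilinear sum as above. By (b), the average is $O((\log X)^{20}y^{-1/32})$. Sum over the at most $2^{9L^2}$ characters, and apply Markov's inequality and Fourier inversion.
\end{proof}

\subsection{The Lagrangian model}

Let $S$ contain $\Sigma$ and all primes up to $X$. Put $A_i=A(d_id)$, with $p_0=x_0$. The indices of $A_i$ outside the core form its \emph{border}, which has at most $b$ elements. By (c) with $ac=-1$, Proposition \ref{prop:class} applies.

Let $E_{i,+}$ be the value of $\bar A_i$ at a base point of the box, and put $E_{i,-}=E_{i,+}^\top$. Since types are fixed,
\[
\bar A_i=E_{i,+}+B,\qquad\bar A_i^\top=E_{i,-}+B.
\]
Here $B$ is independent of $i$, symmetric, supported on the core, and has zero row sums. Its off-diagonal entries are the changes in the $\xi_{jl}$.

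Put $\mathsf E=\F^{n+1}/\langle\mathbf1\rangle$. Its dual $\mathsf E^*$ is the space of core vectors of even weight. Let $\mathsf S=\mathsf E\oplus\mathsf E^*$, with its usual symplectic form, and let $\mathsf O=0\oplus\mathsf E^*$. Taking the graph $\Gamma$ of $B$ identifies the possible $B$ with the Lagrangians complementary to $\mathsf O$. By Lemma \ref{lem:legendre}, $\Gamma$ is uniform up to a factor $1\pm e^{-L^4}$.

For $\alpha=(i,\pm)$, let $Z_\alpha$ be the space of vectors $z$ such that $E_\alpha z$ vanishes on the border and has even weight. We also require $z_0=0$, except when $\alpha=(i,-)$ and $d_i>0$. Thus $Z_\alpha$ is defined by at most $b+2$ equations. Let $\Lambda_\alpha\subseteq\mathsf S$ be its image under
\[
z\longmapsto(z|_{\mathrm{core}},\,E_\alpha z).
\]

\begin{lemma}\label{lem:model}
This map is injective, $\dim\Lambda_{i,+}=n-e_i$, and $\Lambda_{i,-}=\Lambda_{i,+}^\perp$. The map identifies the right and left kernels of $A_i^\circ\bmod2$ with $\Gamma\cap\Lambda_{i,+}$ and $\Gamma\cap\Lambda_{i,-}$.
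\end{lemma}

\begin{proof}
Suppose that $z\ne0$ is constant on the core and $E_\alpha z=0$. If $z$ vanishes on the core, then \eqref{eq:redei} shows that the square class of $\Delta_z$ or $p_z$ violates (c). Otherwise $\alpha=(i,-)$, $d_i>0$ and $p_z=a'd/c$, where $c\mid d'$ and $a'>0$ is supported on $\Sigma$. Then the class of $-a'd_ic$ violates (c). This proves injectivity.

The parity condition is automatic for $(i,-)$, because $A_i\mathbf1=0$. By Proposition \ref{prop:class}, it is also automatic for $(i,+)$ when $d_i<0$. Counting equations gives $\dim\Lambda_{i,\pm}\ge n\mp e_i$. The two spaces are orthogonal, since $w^\top E_{i,+}v=v^\top E_{i,-}w$. So equality holds. Finally, $(E_\alpha+B)z=0$ says that $E_\alpha z=Bz$, which gives the last assertion.
\end{proof}

From now on we identify $Z_\alpha$ with $\Lambda_\alpha$. Define $H$ by letting $n-H$ be the largest dimension in which two of the spaces $\mathsf O,\Lambda_\alpha$ meet.

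\begin{lemma}\label{lem:H}
The mean of $2^{-H}$ over $\mathcal F(X)$, taken as zero outside admissible boxes, is $\lesssim\delta^{1/2}$.
\end{lemma}

\begin{proof}
We have $\dim\Lambda_\alpha\cap\mathsf O\le b+1$. By \eqref{eq:mean}, the mean of $2^{b-n}$ is $\lesssim L^{O(1)}(\log X)^{-1/2}$.

Now take distinct $\alpha=(i,\pm)$ and $\beta=(j,\pm)$, and put $\bu=([-1/p])_{p\mid d}$. On the rows and columns belonging to $d$, reciprocity gives
\begin{equation}\label{eq:diff}
E_\alpha+E_\beta=\diag([a/p])+\epsilon\,\bu\bu^\top.
\end{equation}
Here $(a,\epsilon)=(d_id_j,0)$ if the signs agree, and $(a,\epsilon)=(-d_id_j,1)$ otherwise. By hypothesis $a$ is not a square. Let $T$ be the set of indices $p\mid d$ with $[a/p]=1$. Let $\mathcal K$ be the space of vectors $z$ on the frozen indices such that $\sum_qz_q[q/p]=0$ at every core index $p\notin T$. Put $g=\dim\mathcal K$.

The space $\Lambda_\alpha\cap\Lambda_\beta$ consists of the pairs $(z,z')\in Z_\alpha\times Z_\beta$ with equal images. On a subspace of codimension $O(\omega_0)$, the vectors $z,z'$ vanish on $\Sigma$, agree on the core, and are orthogonal to $\bu$. There \eqref{eq:diff} gives $E_\beta(z+z')=\diag([a/p])z$ on the rows of $d$, and so $z+z'\in\mathcal K$. After at most $g$ further conditions we have $z=z'$, and hence $z|_T=0$.

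Such a $z$ has $n+1+f-|T|$ free coordinates, and it is killed by the frozen rows of $E_\alpha$. On the core columns outside $T$, those rows have rank at least $f-g-1$. Therefore
\[
\dim\Lambda_\alpha\cap\Lambda_\beta\le n-|T|+2g+O(\omega_0).
\]

If $g\le1$, we use that the mean of $2^{-|T|}$ is $\lesssim\delta^{1/2}$, by \eqref{eq:mean}. If $g\ge2$, there are distinct divisors $c_1,c_2>1$ of $d'$ such that $T$ contains every core prime with $(c_1/p)=-1$ or $(c_2/p)=-1$. By \eqref{eq:char}, the primes in $(y,X]$ with this property have reciprocal sum at least $\frac34L-O(\log L)$. Use $g\le f$, and apply \eqref{eq:mean} for each choice of $d',c_1,c_2$. This case contributes
\[
\lesssim L^{O(1)}(\log X)^{-3/8}\sum_{d'}\frac{16^{\omega(d')}}{d'}\ll(\log X)^{-1/3}\ll\delta^{1/2}.\qedhere
\]
\end{proof}

\subsection{Equidistribution of higher symbols}

For a function $g$ on a product of finite sets, put
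\[
\|g\|_\square=\sup\Bigl|\E\,g\prod_jb_j\Bigr|,
\]
where $|b_j|\le1$ and $b_j$ does not depend on the $j$-th variable. Call a set $J$ of core indices \emph{graded} if, for every $i$, its $i$-th smallest endpoint $t$ satisfies $\log t\ge2^iL^5$.

\begin{proposition}\label{prop:symbols}
Every admissible box has a marking with the following property. Let $J$ be graded of size $k$, where $2\le k\le L$. Let $\ell\notin J$ satisfy $\log t_\ell\ge4^kL^7$, and let $\lambda\in\F^J$ be nonconstant. Then
\[
g(x_J,x_\ell)=(-1)^{\sum_{j\in J}\lambda_jc_{\{x_i:i\in J\setminus j\},x_j}(\phi_{x_\ell})}
\]
satisfies $\|g\|_\square\le e^{-L^4}$.
\end{proposition}

\begin{proof}
Conjugate the $\iota_p$ by independent Haar-random elements of $G$. Then choose the $\phi_p$ independently and uniformly in their fibres. There are $e^{O(L)}$ triples $(J,\ell,\lambda)$, so it is enough to prove $\E\|g\|_\square\ll e^{-L^5/10}$ for each. Relabel $J$ as $1,\dots,k$ in increasing order of size. Put $T=t_k$ and $\Xi=2^kL^5$, so that $\log T\ge\Xi$. We condition on the $\iota_p$ with $p\notin X_\ell$.

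\emph{Passing to cubes.} Cauchy--Schwarz in the first variable gives
\[
\|g\|_\square^2\le|X_1|^{-1}+\E_{x_1^0\ne x_1^1}\|g(x_1^0,\cdot)g(x_1^1,\cdot)\|_\square.
\]
Iterating, we obtain
\begin{equation}\label{eq:cs}
\|g\|_\square\le\sum_{j\le k}|X_j|^{-2^{-j}}+\Bigl(\E_{\mathrm{cube}}\bigl|\E_{p\in X_\ell}(-1)^{\theta(\phi_p)}\bigr|\Bigr)^{2^{-k}}.
\end{equation}
A cube is a choice of $x_j^0\ne x_j^1$ in $X_j$ for each $j\le k$, and $\theta$ is the sum of $\sum_j\lambda_jc_{\{x_i:i\ne j\},x_j}$ over its $2^k$ vertices. The first sum in \eqref{eq:cs} is at most $ke^{-L^5/2}$. By Jensen's inequality, it remains to bound the expected value of the cube average by $e^{-\Xi/10}$.

\emph{The function $\theta$.} Let $F$ act on $R_j=\F[T_i:i\ne j]/(T_i^2)$, with both $\tau_{x_i^0}$ and $\tau_{x_i^1}$ acting as $1+T_i$ and the other inertia groups acting trivially. Let $\psi_j:F\to R_j$ be the crossed homomorphism sending $\tau_{x_j^0}$ and $\tau_{x_j^1}$ to $1$ and the other inertia groups to $0$. When the two variables of each pair are identified, the monomials that become the top monomial are those containing one prime from each pair. Hence
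\[
\theta=\sum_j\lambda_j\operatorname{top}(\psi_j),
\]
where $\operatorname{top}$ is the coefficient of $\prod_{i\ne j}T_i$.

Let $F'$ be the common kernel of the characters of the fields $\Q\bigl(\sqrt{(x_j^0x_j^1)^*}\bigr)$. It contains $\ker\pi$ and acts trivially on every $R_j$. So
\begin{equation}\label{eq:equiv}
\theta(h\gamma)=\theta(h)+\theta(\gamma)\qquad(h\in F',\ \gamma\in F).
\end{equation}
Put $s_j=\tau_{x_j^0}$, and choose $i,i'$ with $\lambda_i\ne\lambda_{i'}$. At $[s_i,s_{i'}]\in F'$ we have $\psi_i=T_{i'}$ and $\psi_{i'}=T_i$, and the other $\psi_j$ vanish. Taking the commutator with a further $s_j$ multiplies the two nonzero values by $T_j$. Doing so for all remaining $j$ gives an element $h_0\in F'$ with $\theta(h_0)=1$. It lies in the normal closure of $s_k$.

\emph{Averaging over markings.} Let $\pi_0:F_0\to G_0$ be obtained from $\pi$ by killing the inertia groups at all primes outside the cube. Then $\theta$ factors through $F_0$, and $\pi_0$ is fixed by our conditioning. Moreover, $\ker\pi$ maps onto $\ker\pi_0$. So the images in $F_0$ of the $\phi_p$, $p\in X_\ell$, are independent, and each is uniform on the preimage of the Frobenius class of $p$.

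Let $\Theta(p)$ be the mean of $(-1)^{\theta(\phi_p)}$. By independence, we may replace $(-1)^{\theta(\phi_p)}$ by $\Theta(p)$ in the cube average at a cost of $|X_\ell|^{-1/2}$. If $\theta$ is nonzero on $\ker\pi_0$, then $\Theta=0$ by \eqref{eq:equiv}. Otherwise $\theta$ is a function on $G_0$.

Fix the first $k-1$ pairs, and let only $\bt=(x_k^0,x_k^1)$ vary. Sort the $p\in X_\ell$ by their decomposition field $M$ in $\Q\bigl(\sqrt{(x_j^0x_j^1)^*}:j<k\bigr)$. There are at most $2^k$ such fields. When $\theta$ descends, $\Theta(p)$ is the average, over the primes $\mathfrak p\mid p$ of $M$, of a class function on $G_M$ evaluated at $\operatorname{Frob}_{\mathfrak p}$. This class function is the conjugation average of $(-1)^\theta|_{G_M}$.

The image of $F'$ has index at most $4$ in $G_M$. By \eqref{eq:equiv}, the class function is a combination of the constituents $\varrho$ of the representation induced from $(-1)^\theta|_{F'}$, with coefficients bounded by $1$. There are at most four constituents, each of dimension at most $4$. Each is unramified outside the cube. Each is ramified above $x_k^0$, since $\varrho(h_0)$ has the eigenvalue $-1$.

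Fix $M$, and choose one such $\varrho_\bt$ for each $\bt$, or zero if there is none. By (b), it suffices to prove
\begin{equation}\label{eq:sieve}
\E_\bt|S_\bt|\le t_\ell\,e^{-\Xi/5},\qquad S_\bt=\sum_{\mathfrak p\in\mathcal P}\operatorname{tr}\varrho_\bt(\operatorname{Frob}_{\mathfrak p}),
\end{equation}
for any fixed set $\mathcal P$ of primes of $M$ with norms in $X_\ell$.

\emph{The large sieve.} Let $a_\bt$ be completely multiplicative on the ideals of $M$, with $a_\bt(\mathfrak p)=\operatorname{tr}\varrho_\bt(\operatorname{Frob}_{\mathfrak p})$. We put $a_\bt(\mathfrak p)=0$ if $\mathfrak p$ lies above the cube or $\mathrm N\mathfrak p\le100$. For a large absolute constant $C_1$, set
\[
h=\Bigl\lceil\frac{C_1k2^k\log T}{\log t_\ell}\Bigr\rceil,\qquad N=(2t_\ell)^h,\qquad
\Pi(\bt,\bt')=\sum_{\mathfrak n}a_\bt(\mathfrak n)\overline{a_{\bt'}(\mathfrak n)}\,e^{-\mathrm N\mathfrak n/N}.
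\]
Then $h\le(\log X)^2$ and $\log\log N=O(L)$. The hypothesis on $t_\ell$ gives $(\log T)/h\ge\Xi$. Bounding by the Euler product at $1+1/\log N$ shows that, for all $\bt,\bt'$,
\[
|\Pi(\bt,\bt')|\le N(\log N)^{O(2^k)}\le NT^{1/10}.
\]

Suppose that $\bt$ and $\bt'$ are disjoint and both representations are nonzero. They ramify at different primes, so $\varrho_\bt\otimes\bar\varrho_{\bt'}$ has no trivial constituent. Finite $2$-groups are monomial, so its $L$-function is a product of entire Hecke $L$-functions. These have total degree $O(2^k)$ over $\Q$. They are tamely ramified at no more than $2k+2$ rational primes, all at most $2T$, so the total conductor is $T^{O(k2^k)}$. The convexity bound \cite{Rad} gives
\[
|L(\tfrac34+i\tau)|\le\bigl(T^k(2+|\tau|)\bigr)^{O(2^k)},
\]
with an absolute implied constant. On $\Re s\ge\frac34$, the Dirichlet series of $a_\bt\bar a_{\bt'}$ is this $L$-function times a holomorphic Euler product of size $\exp(O(k2^k))$. Mellin inversion now gives
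\[
|\Pi(\bt,\bt')|\le N^{3/4}T^{O(k2^k)}\le N/T.
\]
The pairs fail to be disjoint with probability $O(1/|X_k|)$. Hence $\E_{\bt,\bt'}|\Pi|\le NT^{-1/2}$.

Write $S_\bt^h=\sum\kappa(\mathfrak n)a_\bt(\mathfrak n)$. The coefficients $\kappa$ are supported on norms at most $N$, and $\sum\kappa^2\le h!\,|\mathcal P|^h\le(h2^kt_\ell)^h$. Choose unimodular $\zeta_\bt$ with $|S_\bt|^h=\zeta_\bt S_\bt^h$, and apply Cauchy--Schwarz in $\mathfrak n$. This gives
\[
\bigl(\E_\bt|S_\bt|^h\bigr)^2\le3(h2^kt_\ell)^hNT^{-1/2}.
\]
By H\"older's inequality, $\E_\bt|S_\bt|\ll t_\ell(h2^k)^{1/2}e^{-\Xi/4}$. This proves \eqref{eq:sieve}.
\end{proof}

\section{Joint coranks and higher pairings}\label{sec:joint}

\subsection{Intersections with a random Lagrangian}

We use the following facts from \cite{Wood}. The measure $\mu_e$ is the limiting law of the cokernel of a Haar-random $N\times(N+e)$ matrix over $\Z_2$. Under $\mu_e$, the mean number of surjections onto a finite abelian $2$-group $G'$ is $|G'|^{-e}$. Thus the function $M_u(x)=\prod_{j=0}^{u-1}(2^x-2^j)$ has $\pi_e(M_u)=2^{-ue}$.

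The truncated inversion of Xu and Zhu \cite[Theorem 4.3]{XZ} gives
\begin{equation}\label{eq:inv}
\|\sigma\|_1\ll\sum_{u\le D}2^{-\binom u2}|\sigma(M_u)|+2^{-\binom{D+1}2}|\sigma|(M_{D+1})
\end{equation}
for every $D\ge0$ and every finite signed measure $\sigma$ on $\Z_{\ge0}$. They state it for the Gaussian binomials $M_u/|\mathrm{GL}_u(\F)|$.

Let $K\subseteq\mathsf S$ have dimension $u$. It can lie in $\Gamma$ only if it is isotropic and $K\cap\mathsf O=0$. For such $K$, write $\Lambda_K$ for the image of $\Lambda\cap K^\perp$ in $K^\perp/K$. This operation commutes with orthogonal complements. The map $\Gamma\mapsto\Gamma/K$ is a bijection from the $\Gamma\supseteq K$ onto the Lagrangians complementary to $\mathsf O_K$. Hence
\begin{equation}\label{eq:contain}
\Prob(K\subseteq\Gamma)=2^{\binom{n-u+1}2-\binom{n+1}2}=2^{-un+\binom u2}.
\end{equation}
In particular, $n_i=\dim\Gamma\cap\Lambda_i$ satisfies
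\begin{equation}\label{eq:crude}
\E M_u(n_i)\le2^{\binom u2-ue_i}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:rmt}]
We induct on $m$, starting from the empty case $m=0$. We may assume $H\ge1$. Draw $u$ vectors of $\Lambda_m$ uniformly and independently. Let $2^{-\binom u2}p_u$ be the probability that they are pairwise orthogonal. Call such a tuple \emph{good} if no nontrivial combination of it lies in any of the other $2m$ spaces. Let $2^{-\binom u2}p_u^*$ be the probability of a good tuple.

The form on $\Lambda_m$ has rank at least $H-1$. Detecting orthogonality by characters gives $p_u\le1+2^{\binom u2+1-H}$. After a linear change of variables, a combination that violates goodness is the first vector. So $p_u-p_u^*\ll4^u2^{-H}p_{u-1}$. A good tuple imposes $u$ independent conditions on a further vector, so $p_{u+1}=p_u+O(2^u(p_u-p_u^*))$. It follows that
\[
p_u,\ p_u^*=1+O(\gamma_u),\qquad\gamma_u=2^{O(u)-H}\bigl(1+2^{\binom u2-H}\bigr).
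\]

Let $K$ be spanned by a good tuple, and condition on $K\subseteq\Gamma$. For $i<m$, the space $(\Lambda_i)_K$ has dimension $n-u-e_i$ and meets $\Gamma/K$ in dimension $n_i$. Reduction raises the dimension of a pairwise intersection by at most $u$. So the induction hypothesis applies in $K^\perp/K$, with $H-2u$ in place of $H$. Put $\mathbf n'=(n_1,\dots,n_{m-1})$ and $\pi'=\bigotimes_{i<m}\pi_{e_i}$. Summing over tuples with \eqref{eq:contain}, we get
\[
\sum_{\mathbf a}\bigl|\E[M_u(n_m)1_{\mathbf n'=\mathbf a}]-2^{-ue_m}\pi'(\mathbf a)\bigr|\ll\gamma_u+p_u2^{2u-H}\ll\gamma_u.
\]

Apply \eqref{eq:inv}, with $D=\lceil\sqrt{2H}\rceil$, to each signed measure $\Prob(\mathbf n'=\mathbf a,\ n_m=\cdot)-\pi'(\mathbf a)\pi_{e_m}$. Summing over $\mathbf a$ bounds the required norm by a constant times
\[
\sum_{u\le D}2^{O(u)-H}\bigl(2^{-\binom u2}+2^{-H}\bigr)+2^{-\binom{D+1}2}(p_{D+1}+1)\ll2^{-H}.\qedhere
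\]
\end{proof}

\subsection{The good event}

Return to an admissible box, and assume that $H$ exceeds a large constant depending on $m$. Let $\mathcal G$ be the event that the sum of the $2m$ spaces $\Gamma\cap\Lambda_\alpha$ is direct and that $\dim\Gamma\cap\Lambda_{i,+}\le\sqrt{2H}$ for all $i$.

\begin{lemma}\label{lem:good}
We have $\Prob(\mathcal G^c)\ll2^{-H}$.
\end{lemma}

\begin{proof}
By \eqref{eq:crude}, $\Prob(n_i\ge u)\ll2^{-u^2/2}$. If the sum is not direct, take a shortest relation $z_0+\dots+z_s=0$ between nonzero vectors from different summands. Then $1\le s<2m$, and $z_1,\dots,z_s$ are independent. Given $z_2,\dots,z_s$, the vector $z_1$ lies in one coset of a pairwise intersection. So there are $O(2^{sn-H})$ candidate relations. By \eqref{eq:contain}, each lies in $\Gamma$ with probability $O(2^{-sn})$.
\end{proof}

\subsection{Equidistribution of the higher pairings}

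Fix a marking as in Proposition \ref{prop:symbols}, and put $\mathcal L_k=(A_i\bmod2^k)_{i\le m}$. Let $V_{i,k}$ and $W_{i,k}$ be the reductions modulo $2$ of the right and left kernels of $A_i^\circ\bmod2^k$. For $k\ge2$, define a pairing on $W_{i,k-1}\times V_{i,k-1}$ by
\[
(w,v)\longmapsto2^{1-k}\,\tilde w^\top A_i^\circ\tilde v\bmod2,
\]
where $\tilde w$ and $\tilde v$ are lifts lying in the kernels modulo $2^{k-1}$. The Smith normal form and Proposition \ref{prop:class} show the following.
\begin{itemize}
\item $\dim V_{i,k}$ is the $2^k$-rank of $2\Cl_{\Q(\sqrt{d_id})}$.
\item $\dim W_{i,k}=\dim V_{i,k}+e_i$.
\item The pairing is well defined, with kernels $W_{i,k}$ and $V_{i,k}$.
\end{itemize}

Put $\mathcal T_k=\bigoplus_iW_{i,k}\otimes V_{i,k}$. The $m$ pairings together form a linear functional $\beta_k$ on $\mathcal T_{k-1}$. Define
\[
\mathcal N_k=\E\bigl[1_{\mathcal G}(|\mathcal T_k|-1)\bigr],\qquad
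\varepsilon_k=\E\Bigl[1_{\mathcal G}\sum_{0\ne t\in\mathcal T_{k-1}}\bigl|\E\bigl((-1)^{\beta_k(t)}\mid\mathcal L_{k-1}\bigr)\bigr|\Bigr].
\]
Let $r_j$ count the cells of the box with $\log t\ge2^jL^5$, and let $r_k'$ count those with $\log t\ge4^kL^7$. For a large constant $C_2=C_2(m)$, put
\[
\upsilon_k=\min\Bigl(r_k',\ \min_{1\le j\le k}(r_j+j-k)\Bigr),\qquad
R=\exp(C_2\sqrt L\log L),\qquad\eta_k=R\,2^{b-\upsilon_k/2}.
\]
The sequence $\eta_k$ is nondecreasing.

\begin{proposition}\label{prop:higher}
We have $\mathcal N_1\le R$. For $2\le k\le L$, we have
\[
\varepsilon_k\le\eta_k\mathcal N_{k-1}^{1/2}+\eta_k^2/4.
\]
\end{proposition}

\begin{proof}
\emph{Kernel tuples.} Consider a nonzero tensor whose components have ranks $\rho_1,\dots,\rho_m$. It has exactly $g_\rho=\prod|\mathrm{GL}_{\rho_i}(\F)|\asymp2^{\sum\rho_i^2}$ shortest expressions $\sum_\nu w_\nu\otimes v_\nu$, where the terms are grouped by their field index $i_\nu$. Put $\bz=(v_1,w_1,v_2,w_2,\dots)$. This tuple has length $s=2\sum\rho_i$, and $s\ll\sqrt H\ll\sqrt L$ on $\mathcal G$.

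On $\mathcal G$, the entries of $\bz$ are independent in $\Gamma$, and hence in $\mathsf E$. So for some set $Y$ of $s+1$ core indices they are independent in $\F^Y/\langle\mathbf1\rangle$. We then call $\bz$ \emph{$Y$-independent}. There are $\exp(O(\sqrt L\log L))$ choices of $((\rho_i),Y)$, and we fix one.

Let $\mathcal Z$ be the set of all tuples in $\prod_\nu(Z_{i_\nu,+}\times Z_{i_\nu,-})$ whose last $s-2$ entries are pairwise orthogonal in $\mathsf S$. Every tuple lying in $\Gamma$ belongs to $\mathcal Z$. With $p_*=2^{1-sn+\binom s2}$, we claim that
\begin{equation}\label{eq:count}
p_*|\mathcal Z|\ll4^sg_\rho.
\end{equation}

To see this, detect orthogonality by characters. They are indexed by alternating matrices of size $s-2$, which we cut into blocks according to the labels $\alpha$. Let $j$ be the largest rank of a block other than those joining $(i,+)$ to $(i,-)$. For such a block, the pairing between the two spaces $\Lambda_\alpha$ has rank at least $H-1$. So the character is $(-1)^q$ for a quadratic form $q$ whose polar form has rank at least $j(H-1)$. Its mean is at most $2^{-j(H-1)/2}$ in absolute value. At most $2^{\sum\rho_i^2+O(sj)}$ matrices have a given $j$. Since $s\ll\sqrt H$ and $H$ is large, the sum over $j$ is $O(g_\rho)$. This proves \eqref{eq:count}.

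\emph{Resampling.} Let $x$ denote the coordinates outside $Y$, and let $\bz$ be $Y$-independent. The condition $\bz\subset\Gamma$ prescribes $B\bz$. The rows $\bz_j\in\F^s$, $j\in Y$, are affinely independent.

Suppose that the symbols meeting $Y$ are uniform. For each core index $l\notin Y$, the symbols between $l$ and $Y$ make $(B\bz)_l=\sum_{j\ne l}B_{lj}(\bz_l+\bz_j)$ uniform in $\F^s$. These rows are independent. After that, at most one choice of the symbols inside $Y$ works. So Lemma \ref{lem:legendre} gives
\begin{equation}\label{eq:resample}
\Prob(\bz\subset\Gamma\mid x)\le2\cdot2^{-s(n-s)-\binom{s+1}2}=p_*
\end{equation}
outside a proportion $e^{-L^4}$ of the $x$. Since $|\mathcal Z|\le\exp(O(L^{3/2}))$, the bounds \eqref{eq:count} and \eqref{eq:resample} give $\mathcal N_1\le R$.

Let $\mathcal E_\bz$ be the event that $\mathcal G$ holds and that $v_\nu\in V_{i_\nu,k-1}$ and $w_\nu\in W_{i_\nu,k-1}$ for all $\nu$. We take it to be empty if $\bz$ is not $Y$-independent. Lift vectors to have entries $0$ and $1$, and put
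\[
\chi_\bz=\exp\Bigl(2\pi\sqrt{-1}\;2^{-k}\sum_\nu w_\nu^\top A_{i_\nu}v_\nu\Bigr).
\]
Changing the lifts multiplies $\chi_\bz$ by a unimodular function of $\mathcal L_{k-1}$. So there are functions $\Phi_\bz$ of $\mathcal L_{k-1}$, bounded by $1_{\mathcal E_\bz}$, such that our choice of $((\rho_i),Y)$ contributes at most
\begin{equation}\label{eq:contr}
g_\rho^{-1}\sum_{\bz\in\mathcal Z}\E_x\Psi_\bz(x),\qquad\Psi_\bz(x)=\E(\Phi_\bz\chi_\bz\mid x),
\end{equation}
to $\varepsilon_k$. By \eqref{eq:resample},
\begin{equation}\label{eq:l2}
\sum_\bz\|\Psi_\bz\|_2^2\le p_*\sum_\bz\Prob(\mathcal E_\bz)+|\mathcal Z|e^{-L^4}\le p_*g_\rho\mathcal N_{k-1}+|\mathcal Z|e^{-L^4}.
\end{equation}

\emph{Classes of tuples.} List the $n-s$ core indices outside $Y$ in increasing order of $t_j$. Let $j(v_1)$ be the length of the longest initial segment on which $v_1$ is constant. Let $U$ consist of the last
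\[
\max\bigl(0,\ \min(\upsilon_k-s-2,\ n-s-1-j(v_1))\bigr)
\]
indices, and let $J_0$ be the rest of the list. Put two tuples in the same class if they differ only in $w_1$, and there by a vector supported on $U$.

A class has at least $2^{|U|-b-2}$ elements. A proportion at most $2^{b+3-j}$ of the $v_1$ have $j(v_1)=j$. Since $\upsilon_k\le n+1$, it follows that
\begin{equation}\label{eq:classes}
\#\{\text{classes}\}\ll L\,2^{s+2b-\upsilon_k}|\mathcal Z|.
\end{equation}

\emph{Orthogonality.} Let $\bz\ne\bz'$ lie in one class, and choose $\ell\in U$ at which $w_1$ and $w_1'$ differ. The definition of $U$ has three consequences: $\log t_\ell\ge4^kL^7$; the vector $v_1$ is nonconstant on $J_0$; and, for each $j\le k$, at least $k-j+1$ elements of $J_0$ have $\log t\ge2^jL^5$. Every cell has $\log t\ge2L^5$. So the last $k-1$ elements of $J_0$, together with a suitable further one, form a graded set $J$ on which $v_1$ is nonconstant.

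Write $\E_x\Psi_\bz\overline{\Psi_{\bz'}}$ as an average over $x$ and two independent copies of the coordinates in $Y$. Expand $\Phi_\bz$ and $\Phi_{\bz'}$ in additive characters of $\mathcal L_{k-1}$, at a cost of $\exp(O(L^3))$. Fix all variables except those in $J\cup\{\ell\}$. By Lemma \ref{lem:degree}, each additive character is a product of unimodular functions that omit a variable. For the remaining phases, use
\[
w^\top Av=\sum_{p\ne q}w_p(v_q-v_p)A_{pq}.
\]

The nondegenerate terms in Lemma \ref{lem:degree} do not depend on $D_0$. They are therefore the same for both copies of the $Y$-coordinates. As $\bz$ and $\bz'$ differ on $J\cup\{\ell\}$ only in the entry $w_{1,\ell}$, these terms cancel except in row $\ell$. What survives is the function $g$ of Proposition \ref{prop:symbols}, with $\lambda_j=v_{1,j}+v_{1,\ell}$. Hence
\[
\bigl|\E_x\Psi_\bz\overline{\Psi_{\bz'}}\bigr|\le\exp(O(L^3)-L^4).
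\]

\emph{Conclusion.} On each class we now have
\[
\Bigl|\sum\E_x\Psi_\bz\Bigr|\le\Bigl\|\sum\Psi_\bz\Bigr\|_2\le\Bigl(\sum\|\Psi_\bz\|_2^2\Bigr)^{1/2}+e^{-L^4/3}.
\]
Apply Cauchy--Schwarz over the classes, and insert \eqref{eq:count}, \eqref{eq:l2} and \eqref{eq:classes}. This bounds \eqref{eq:contr} by
\[
O\bigl((L\,8^s\,2^{2b-\upsilon_k}\mathcal N_{k-1})^{1/2}\bigr)+e^{-L^4/4}.
\]
Summing over $((\rho_i),Y)$ proves the proposition, because $\eta_k^2\ge2^{-3L}$.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\subsection{Uniform independence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K_0$ be the largest integer with $2^{K_0}\le(\log X)^{0.26}$. We claim that, on an admissible box, the distance from $\bigotimes\mu_{e_i}$ is
\begin{equation}\label{eq:box}
\ll2^{-H}+2^{-K_0}+R\sum_{2\le k\le K_0}2^{-k/2}\eta_k.
\end{equation}
We may assume that $H$ is large. Since $\beta_k$ vanishes on $\mathcal T_k\subseteq\mathcal T_{k-1}$, Proposition \ref{prop:higher} gives
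\[
\mathcal N_k\le\tfrac12(\mathcal N_{k-1}+\varepsilon_k)\le\tfrac12\bigl(\mathcal N_{k-1}^{1/2}+\eta_k/2\bigr)^2.
\]
Hence $\mathcal N_k^{1/2}\ll2^{-k/2}R+\eta_k$. Let $K\le K_0$ be maximal such that $K=1$ or $\eta_K\le2^{-K/2}$. Then $\varepsilon_k\ll R2^{-k/2}\eta_k$ for $2\le k\le K$. If $K<K_0$, maximality also gives $2^{-K-1}\le2^{-(K+1)/2}\eta_{K+1}$.

For Haar-random matrices, each pairing is uniform given the lower digits. So under $\bigotimes\mu_{e_i}$, the vectors of $2^k$-ranks form a Markov chain. Its initial law is $\bigotimes\pi_{e_i}$. A step from $(n_i)$ takes the kernel dimensions of independent uniform $(n_i+e_i)\times n_i$ matrices.

Restrict the measure on the box to $\mathcal G$, which is determined by $\mathcal L_1$. By Theorem \ref{thm:rmt} and Lemmas \ref{lem:model} and \ref{lem:good}, the first rank vector has the initial law of the chain up to $O(2^{-H})$. By Fourier inversion, $\varepsilon_k$ bounds the mean $\ell^1$-distance between the conditional law of $\beta_k$ and the uniform law. Replace the transitions by those of the chain, one at a time. This shows that the first $K$ rank vectors have the required joint law up to
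\[
O\Bigl(2^{-H}+\sum_{2\le k\le K}\varepsilon_k\Bigr).
\]
These ranks determine the groups when the $K$-th vector is zero. Under $\bigotimes\mu_{e_i}$ it is nonzero with probability $O(2^{-K})$, by the surjection moment for $\Z/2^K$. This proves \eqref{eq:box}.

It remains to average over boxes. Put $\gamma=1-2^{-1/2}=0.2928\ldots$. We have
\[
2^{-(k+\upsilon_k)/2}\le2^{-(k+r_k')/2}+\sum_{j\le k}2^{-(j+r_j)/2}.
\]
By \eqref{eq:mean}, the mean of $2^{b-(k+\upsilon_k)/2}$ is therefore
\[
\lesssim L^{O(1)}(\log X)^{-\gamma}\Bigl(2^{(2\gamma-1/2)k}+\sum_{j\le k}2^{(\gamma-1/2)j}\Bigr)\ll(\log X)^{-0.27}\qquad(k\le K_0).
\]
Now use $R=(\log X)^{o(1)}$ and Lemmas \ref{lem:cover} and \ref{lem:H}. We obtain
\[
\Err(X)\lesssim\delta^{1/2}+(\log X)^{-0.26}\ll\delta^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:size}]
The indicator of $(a/p)\ne1$ is at least $\frac12(1-(a/p))$. So \eqref{eq:char} gives
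\[
\exp(-\DD(ac))\ll\Bigl(\frac{\log(4|a|c)}{\log X}\Bigr)^{1/2}.
\]
Since $|a|\le2Q^m$, it follows that $\delta\ll(\log Q/\log X)^{1/2}$. Under GRH, use Littlewood's bound $L(\sigma,\chi)\ll\log\log q$ in \eqref{eq:char}. It holds for $\sigma\ge1$ and nonprincipal $\chi$ modulo $q$.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(i) Constants may now depend on $d_1$, $d_2$ and a small $\epsilon>0$. Let $n_i$ be the two $4$-ranks, and put $Y_i=2^{n_i}-1$. Let $h(d)$ count the primes $p\mid d$ with $(-d_1d_2/p)=-1$. On an admissible box, \eqref{eq:diff} shows that the pairing between $\Lambda_{1,+}$ and $\Lambda_{2,+}$ has rank at most $h(d)+O(1)$. Count the orthogonal pairs that are independent modulo $\mathsf O$. For uniform $\Gamma$, \eqref{eq:contain} then gives
\[
\E Y_1Y_2\ge2^{-e_1-e_2}\bigl(1+2^{-h(d)-O(1)}\bigr)-O(2^{b-n}),\qquad\E Y_i\le2^{-e_i}.
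\]

By \eqref{eq:crude}, each moment of $Y_i$ is bounded. So replacing $Y_i$ by $Y_i'=\min(Y_i,(\log X)^\epsilon)$ changes these means by $O(1/\log X)$. By Wirsing's mean-value theorem, the mean of $2^{-h(d)}$ over $\mathcal F(X)$ is $\asymp(\log X)^{-1/4}$. The inadmissible $d$ have proportion $O((\log X)^{-0.29})$, and the mean of $2^{b-n}$ obeys the same bound. Hence
\[
\operatorname{Cov}(Y_1',Y_2')\gg(\log X)^{-1/4}
\]
on $\mathcal F(X)$. Under a product measure this covariance is zero, and $Y_1'Y_2'\le(\log X)^{2\epsilon}$. So the distance to any product measure is $\gg(\log X)^{-1/4-2\epsilon}$.

(ii) Let $\mathcal F'$ be the set of odd squarefree $d\le X$ with $(q/p)=1$ for all $p\mid d$. Erd\H{o}s and Ruzsa \cite{ER} show that sieving $[1,X]$ by primes of bounded reciprocal sum leaves a positive proportion. Discarding the integers with a large square factor, and passing to squarefree parts, gives $|\mathcal F'|\ge\kappa X$ with $\kappa=\kappa(A)>0$. For $d\in\mathcal F'$, the R\'edei matrix of $-qd$ is that of $-d$ with a zero row and column added. So $n_2=n_1+1$.

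Run Section \ref{sec:box} for the single multiplier $-1$, and let types also record $(q/p)$. Lemmas \ref{lem:cover}--\ref{lem:H} are unaffected, and each box now lies inside or outside $\mathcal F'$. By Theorem \ref{thm:rmt}, $n_1$ has law $\pi_0+o(1)$ on $\mathcal F'$. Therefore
\[
\Prob(n_1=j,\ n_2=j+1)\ge\kappa\pi_0(j)-o(1).
\]
Choosing $j$ with $\pi_0(j+1)<\kappa/2$ gives $\Err(X)\gg_A1$.

For the last assertion, Linnik's theorem on the least prime in a progression gives a prime $q\le\exp(X^\epsilon)$ that is $1$ modulo $8$ and modulo every odd prime up to $X^{\epsilon/2}$. This prime has $\DD(q)\le\log(2/\epsilon)+O(1)$.

(iii) Put $s=\lfloor3L\rfloor$. Apply the proof of Lemma \ref{lem:legendre} to the primes $\equiv1\bmod8$ in the first $s$ dyadic intervals above $y$. This gives $s$ such primes that are squares modulo each other. Let $d_0$ be their product, so that $\log d_0\ll L^6$.

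For distinct $q,q'\mid d_0$, the character $(\cdot/qq')$ has modulus $X^{o(1)}$, and so it has mean $o(1)$ on $\mathcal F(X)$. By Chebyshev's inequality, almost all $d$ satisfy $(d/q)=1$ for at least $1.4L$ primes $q\mid d_0$. The corresponding rows of the R\'edei matrix of $-d_0d$ are supported on the columns of $d$. Almost all $d$ have $\omega(d)\le1.1L$. So the $4$-rank of $\Q(\sqrt{-d_0d})$ is at least $0.3L-1$ for almost all $d$, and $\Err(X)\to1$.
\end{proof}

\end{document}
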